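\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,enumerate,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\va}{\bm{a}}
\newcommand{\vb}{\bm{b}}
\newcommand{\vv}{\bm{v}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A power saving for sums of three cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
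\begin{abstract}
For every non-zero integer $k$, we show that the equation $x^3+y^3+z^3=k$ has $O_k(B^{1-\eta})$ non-trivial solutions in integers of size at most $B$, where $\eta>0$ is an absolute constant. The same estimate holds for the integral points outside the lines on any smooth cubic surface with a suitable rational Eckardt point at infinity. The results are unconditional and the implied constants are effective.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Integral points on affine cubic surfaces are expected to be very sparse, but there are few methods for proving this. The best known example is the surface
\begin{equation}\label{eq:cubes}
x^3+y^3+z^3=k,
\end{equation}
where $k$ is a non-zero integer. Its counting function is
\[
N_k(B)=\#\{(x,y,z)\in\ZZ^3\cap[-B,B]^3\colon x^3+y^3+z^3=k\}.
\]
A solution is called \emph{trivial} if $(x+y)(y+z)(z+x)=0$, which can only happen when $k$ is a cube. For cube-free $k\geq 3$, Heath-Brown \cite{HB92} predicted that $N_k(B)$ grows like a constant multiple of $\log B$, and the computations of Booker and Sutherland \cite{BS} support this. More generally, Browning and Wilsch \cite{BW} conjecture that a power of $\log B$ bounds the number of integral points on a smooth log K3 cubic surface, once all polynomially parameterised curves are removed. Such curves do occur. For instance, Mahler's identity \cite{Mahler}
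\[
(9t^4)^3+(3t-9t^4)^3+(1-9t^3)^3=1
\]
produces $\gg B^{1/4}$ non-trivial solutions when $k=1$.

The known upper bounds are far weaker. As $x+y$ divides $k-z^3$, the estimate for the divisor function gives
\begin{equation}\label{eq:classical}
N_k(B)\ll_k B^{1+\eps}.
\end{equation}
For sums of three $e$th powers with $e$ large, the analogue of \eqref{eq:classical} has been improved by the determinant method. Heath-Brown obtained a power saving for $e\geq 8$ in \cite{HB02}, and later the exponent $10/e$ in \cite{HB09}. Salberger's global version of the method \cite{Salberger} gives the exponent $2/\sqrt e$ away from curves of small degree. For $e=3$ all of these exponents exceed $1$. The recent proof of the dimension growth conjecture in degree three by Huang and Liu \cite{HL} concerns projective varieties, and its affine counterpart would only recover \eqref{eq:classical}. As far as we know, the literature contains no bound with an exponent smaller than $1$ for any $k\neq 0$. Our first result supplies one for every $k$.

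\begin{theorem}\label{th:cubes}
Let $\eta=10^{-6}$ and let $k$ be a non-zero integer. Then \eqref{eq:cubes} has $O_k(B^{1-\eta})$ non-trivial solutions in $\ZZ^3\cap[-B,B]^3$. In particular,
\[
N_k(B)=\begin{cases}6B+O_k(B^{1-\eta})&\text{if $k$ is a cube,}\\ O_k(B^{1-\eta})&\text{otherwise.}\end{cases}
\]
\end{theorem}

The feature of \eqref{eq:cubes} that we use is that three of its lines meet in a rational point at infinity. A point with three concurrent lines is called an \emph{Eckardt point}. Suppose that a smooth projective cubic surface over $\QQ$ has a rational Eckardt point in the plane $W=0$, and that none of the three lines through it lies in this plane. If we take $X=0$ to be the tangent plane and complete a square, the surface acquires the shape $XY^2=C(X,Z,W)$, where $C(0,Z,1)$ has three distinct roots. Our second result covers all these surfaces.

\begin{theorem}\label{th:surface}
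Let $\eta=10^{-6}$ and let $C\in\ZZ[X,Z,W]$ be a cubic form such that $C(0,Z,1)$ has three distinct complex roots. Then for any integer $1\leq m\leq B$, the surface
\begin{equation}\label{eq:surface}
xy^2=C(x,z,m)
\end{equation}
has $O_C(B^{1-\eta})$ points in $\ZZ^3\cap[-B,B]^3$ that do not lie on one of its lines. The implied constant is effectively computable and independent of $m$.
\end{theorem}

After a linear change of variables this applies to $a(x^3+y^3)=f(z)$, for any integer $a\neq 0$ and any separable cubic $f\in\ZZ[z]$. In particular it applies to the surfaces $x^3+ky^3+kz^3=1$ studied in \cite{BW}. The uniformity in $m$ also has a consequence for the number $r_3(n)$ of representations of $n$ as a sum of three positive cubes, for which the divisor function gives $r_3(n)\ll n^{1/3+\eps}$.

\begin{corollary}\label{cor:r3}
For any fixed positive integer $k$ we have $r_3(km^3)\ll_k m^{1-\eta}$.
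\end{corollary}

We have not optimised $\eta$. Our implied constants depend on $k$, so that we obtain nothing new about $r_3(n)$ for general $n$. We should also mention that a proof of Vojta's height inequality has very recently been announced; see \cite{Equivariant} for its statement and an application. In view of McKinnon's work on K3 surfaces \cite{McKinnon}, one expects that inequality to lead to much smaller exponents in problems of the present kind. Our argument is independent of it. It uses no Diophantine approximation beyond Dirichlet's theorem, and this keeps all constants effective.

\subsection{Outline}
If $(x,y,z)$ satisfies \eqref{eq:surface}, then $x$ divides $C(0,z,m)$ and $xC(x,z,m)$ is a square. The first condition leaves $O(B^{1+\eps})$ pairs $(x,z)$, and we have to show that the second one fails for nearly all of them. This is the content of the following result, from which we deduce our theorems in Section~\ref{sec:surfaces}. Here and throughout the paper,
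\[
\delta=\frac{1}{700000}.
\]

\begin{prop}\label{prop:main}
Let $g\in\ZZ[Z]$ be a monic separable cubic polynomial, let $G(Z,W)=W^3g(Z/W)$ and let $1\leq m\leq B$. Suppose that $\Psi\in\ZZ[X,Z]$ has degree $3$ in $Z$, with leading coefficient $\psi X$ for an integer $0<|\psi|\leq B^4$. Let $\cS\subset\ZZ^2$ be a set of pairs $(d,z)$ such that
\[
B^{1-3\delta}\leq d\leq B,\quad |z|\leq B,\quad \gcd(d,m)=1,\quad d\mid G(z,m)
\]
and $\Psi(d,z)$ is a square. If no line contains more than $B^{2/3}$ elements of $\cS$, then $\#\cS\ll_g B^{1-\delta+\eps}$.
\end{prop}

Detecting such a square condition by a sieve goes back to Hooley's work on sums of two cubes \cite{Ho63}. In our setting it requires information about the roots of $g$ modulo $d$, for which Hooley's general equidistribution theorem \cite{Ho64} only saves a power of $\log B$. In \cite{Ho78}, Hooley parameterised the roots of $Z^3+2$ by vectors $\va\in\ZZ^3$ of size $A\approx B^{1/3}$. As $\va$ runs along a coordinate line, he was led to Kloosterman sums of length $A$ to a modulus of size $A^3$, about which he had to make a hypothesis. Heath-Brown \cite{HB01} estimated these sums when the modulus has a convenient factorisation. This is enough to find large prime factors of $n^3+2$, where the other moduli may be discarded; see \cite{DM,Ermoshin} for extensions. In an upper bound no moduli may be discarded, and the badly factorable ones are too numerous to be treated trivially.

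We get around this by letting the direction of the line vary over all vectors $\vb$ of small height. The general plan of covering the points by linear spaces of small height, and estimating uniformly on each, is familiar from \cite{HB98}. In Section~\ref{sec:roots} we attach to the line through $\va$ in the direction $\vb$ a modulus $R(\va,\vb)$, which is a cubic form in $\va\wedge\vb$. In Section~\ref{sec:sieve} we obtain a uniform power saving on every line whose modulus factorises well. The main new step is in Section~\ref{sec:lines}. There we show that the factorisations in different directions are almost uncorrelated, so that all but $O(A^{3-c})$ vectors $\va$ lie on many good lines, for some $c>0$. In Section~\ref{sec:divisors} we combine these results, and treat two further ranges that occur only when $g$ is reducible.

\subsection{Conventions}
We always assume that $B$ is sufficiently large. Implied constants may depend on $\eps$ and on the polynomial $g$ or $C$, but never on $m$ or $\Psi$. The value of $\eps>0$ is allowed to change between occurrences. We write $e(x)=\exp(2\pi\sqrt{-1}\,x)$, and a bar denotes a multiplicative inverse. For a real number or vector $\bm{x}$, we let $|\bm{x}|$ be its maximum norm and $\|\bm{x}\|$ its distance from the nearest integral point in this norm. Finally, $[\bm{x},\bm{y},\bm{z}]=\bm{x}\cdot(\bm{y}\wedge\bm{z})$ is the determinant of three vectors, and $0$ counts as a square.

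\section{Background}
\subsection{Polynomials and curves}
We shall use two elementary facts repeatedly. If $g\in\ZZ[Z]$ is monic and separable, then Hensel's lemma gives
\begin{equation}\label{eq:roots}
\#\{\nu\bmod d\colon g(\nu)\equiv 0\bmod d\}\ll_g d^\eps.
\end{equation}
If $f\in\ZZ[t]$ has degree $3$ and $Y\geq 1$, then
\begin{equation}\label{eq:small}
\#\{t\in\ZZ\colon |f(t)|\leq Y\}\ll Y^{1/3}
\end{equation}
uniformly in $f$, since every such $t$ lies within $Y^{1/3}$ of a complex root of $f$.

\begin{lemma}\label{lem:plane}
Let $S\subset\mathbb{A}^3$ be a geometrically irreducible cubic surface over $\QQ$. Any plane over $\QQ$ contains $O(B^{1/2+\eps})$ points of $S\cap\ZZ^3\cap[-B,B]^3$ that do not lie on a line of $S$. The implied constant depends only on $\eps$.
\end{lemma}
\begin{proof}
The plane projects isomorphically onto a coordinate plane, and it meets $S$ in a curve of degree at most $3$. By Bombieri and Pila \cite{BP}, a geometrically irreducible plane curve of degree $j\geq 2$ has $O_j(B^{1/j+\eps})$ integral points in $[-B,B]^2$. We apply this to the components that are not lines.
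\end{proof}

\subsection{Square-full parts}
Let $k_0$ be a non-zero multiple of $210$ of size $B^{O(1)}$, which will be specified in each application. For a non-zero integer $r$, let $r^\flat$ be the product of the primes $p\nmid k_0$ that divide $r$ exactly once, and put $r^\sharp=|r|/r^\flat$. Then $r^\sharp$ is a square-full number times a divisor of $k_0$. Hence
\begin{equation}\label{eq:full}
\#\{f\leq Y\colon f=r^\sharp\text{ for some }r\}\ll B^\eps Y^{1/2}.
\end{equation}

\subsection{Exponential sums}
Fix a Schwartz function $F\colon\RR\to\RR_{\geq 0}$ such that $F\geq 1$ on $[-1,1]$ and $\widehat F$ is supported in $(-1,1)$. The following estimate comes from the $q$-analogue of van der Corput's method. It is the case $k=D=2$ of Heath-Brown \cite[Theorem 2]{HB01}.

\begin{lemma}\label{lem:HB}
Let $q=q_0q_1q_2$ be square-free and coprime to $210$. Let $u,v\in\ZZ[t]$ have degree at most $2$. Suppose that there is no prime $p\mid q$ for which $u\equiv vh\bmod p$ with $h\in\ZZ[t]$ of degree at most $3$. Then for any integer $i$ and any interval $I$ of length $Y\geq 1$, we have
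\[
\sum_{\substack{t\in I\\ \gcd(v(t),q)=1}}e\bigg(\frac{iu(t)\overline{v(t)}}{q}\bigg)\ll q^\eps Y\bigg(\Big(\frac{\Delta}{q_0}\Big)^{1/8}+\Big(\frac{\Delta q_0}{Y^2}\Big)^{1/8}+\Big(\frac{q_1}{Y}\Big)^{1/4}+\Big(\frac{q_2}{Y}\Big)^{1/2}\bigg),
\]
where $\Delta=\gcd(i,q_0)$ and the implied constant depends only on $\eps$.
\end{lemma}

\section{Geometry of numbers and roots of congruences}\label{sec:roots}
In this section we first parameterise the roots of a polynomial congruence by short integer vectors. We then describe how the root varies as the vector moves along a line.

\subsection{Lattices}
The next lemma is a form of Hooley's parameterisation \cite{Ho78}. We state it in terms of integer matrices, as in the Latimer--MacDuffee correspondence, so as to include reducible polynomials.

\begin{lemma}\label{lem:param}
Let $g\in\ZZ[Z]$ be monic and separable of degree $\rho\in\{2,3\}$, with monic irreducible factors $g_i$ of degree $\rho_i$. There is a finite set $\mathcal{M}$ of $\rho\times\rho$ integer matrices with characteristic polynomial $g$ with the following property. Whenever $d\geq 1$ and $g(\nu)\equiv 0\bmod d$, there exist $M\in\mathcal{M}$ and a primitive vector $\va\in\ZZ^\rho$ such that
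\begin{enumerate}[(i)]
\item $\det(\va,M\va,\dots,M^{\rho-1}\va)=d$,
\item $\det(\va,\dots,M^{\rho-2}\va,(M-\nu)\bm{x})\equiv 0\bmod d$ for all $\bm{x}\in\ZZ^\rho$,
\item $|\va|\ll\max_i\gcd(d,g_i(\nu))^{1/\rho_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $K=\QQ[Z]/(g)=\prod_iK_i$ with $K_i=\QQ[Z]/(g_i)$. Let $\theta$ be the class of $Z$ and put $\OO=\ZZ[\theta]$. Let $\xi\in K$ be the class of the polynomial $(g(Z)-g(\nu))/(d(Z-\nu))$ and set $\Lambda=\OO+\ZZ\xi$. This lattice has the basis $1,\dots,\theta^{\rho-2},\xi$, so that $[\Lambda:\OO]=d$ and $1$ is primitive in $\Lambda$. Since $(\theta-\nu)\xi=-g(\nu)/d$ is an integer, we have
\begin{equation}\label{eq:module}
(\theta-\nu)\Lambda\subset\OO.
\end{equation}
In particular $\Lambda$ is an $\OO$-module.

Put $d_i=\gcd(d,g_i(\nu))$. For $i\neq j$ the integer $\gcd(d_i,d_j)$ divides the resultant of $g_i$ and $g_j$, and hence $\prod_id_i\ll d$. Let $\Lambda_i$ and $\OO_i$ be the images of $\Lambda$ and $\OO$ in $K_i$. The group $\Lambda_i/\OO_i$ is cyclic. It is killed by $d$, and by \eqref{eq:module} it is also killed by $g_i(\nu)$. Its order is therefore at most $d_i$. If $\beta\in\Lambda_i$ is non-zero, then $\beta\OO_i\subset\Lambda_i$, and comparing covolumes gives $|N_{K_i/\QQ}(\beta)|\geq 1/d_i$.

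Now fix a norm on $K\otimes\RR$ and dilate each factor $K_i\otimes\RR$ by $d_i^{1/\rho_i}$. The image of $\Lambda$ has covolume $\asymp d^{-1}\prod_id_i\ll 1$, and its non-zero vectors have length $\gg 1$. By Minkowski's second theorem all its successive minima are $\asymp 1$. It thus has a basis in which the length of any vector is comparable with its largest coordinate. Let $M$ be the matrix of multiplication by $\theta$ in the corresponding basis of $\Lambda$, and let $\va$ be the coordinate vector of $1$. The dilation commutes with multiplication by $\theta$, so the entries of $M$ are $O(1)$, and (iii) holds. The vectors $\va,\dots,M^{\rho-1}\va$ form a basis of $\OO$. This gives (i), after changing the sign of a basis vector of $\Lambda$ if necessary. Finally, (ii) follows from \eqref{eq:module}.
\end{proof}

\subsection{Roots along a line}
Let $g$ and $G$ be as in Proposition~\ref{prop:main} and fix an integer matrix $M$ with characteristic polynomial $g$. For $\va,\vb\in\ZZ^3$ we define
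\[
D(\va)=[\va,M\va,M^2\va],\quad \sigma_j=[\va,M\va,M^j\vb],\quad \tau_j=-[\vb,M\vb,M^j\va]
\]
and
\[
R=R(\va,\vb)=\sigma_0\tau_1-\sigma_1\tau_0.
\]
For $j=0,1$, replacing $\va$ by $\va+t\vb$ leaves $\tau_j$ unchanged and replaces $\sigma_j$ by $\sigma_j+t\tau_j$. Hence $R$ is constant on the line $\va+\ZZ\vb$.

Let $E$ be the splitting field of $g$, with ring of integers $\OO_E$. Let $\theta_1,\theta_2,\theta_3$ be the roots of $g$, and fix corresponding eigenvectors $\vv_1,\vv_2,\vv_3\in\OO_E^3$ of $M$. We put
\[
\kappa=[\vv_1,\vv_2,\vv_3],\quad V=\prod_{i<j}(\theta_j-\theta_i),\quad \lambda_i=\lambda_i(\va,\vb)=[\va,\vb,\vv_i].
\]
If $\va=\sum a_i\vv_i$ and $\vb=\sum b_i\vv_i$, then
\begin{equation}\label{eq:D}
D(\va)=\kappa Va_1a_2a_3\quad\text{and}\quad D(\vb)=\kappa Vb_1b_2b_3.
\end{equation}

\begin{lemma}\label{lem:identities}
We have
\begin{align}
\kappa R&=-V\lambda_1\lambda_2\lambda_3,\label{eq:R}\\
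G(\tau_1,\tau_0)&=R\,D(\vb),\label{eq:Gtau}\\
\sigma_0\sigma_2-\sigma_1^2&=\tau_0D(\va).\label{eq:hankel}
\end{align}
\end{lemma}
\begin{proof}
Computing in the basis of eigenvectors, we find that
\[
\sigma_1-\theta_i\sigma_0=[\va,(M-\theta_i)\va,(M-\theta_i)\vb]=g'(\theta_i)a_i\lambda_i.
\]
Replacing $\va$ by $\va+t\vb$ and comparing the coefficients of $t$ gives $\tau_1-\theta_i\tau_0=g'(\theta_i)b_i\lambda_i$. Since $\lambda_3=\kappa(a_1b_2-a_2b_1)$, it follows that
\begin{align*}
(\theta_2-\theta_1)R&=(\sigma_1-\theta_1\sigma_0)(\tau_1-\theta_2\tau_0)-(\sigma_1-\theta_2\sigma_0)(\tau_1-\theta_1\tau_0)\\
&=\kappa^{-1}g'(\theta_1)g'(\theta_2)\lambda_1\lambda_2\lambda_3,
\end{align*}
which is \eqref{eq:R}. Moreover $G(\tau_1,\tau_0)=\prod_i(\tau_1-\theta_i\tau_0)=-V^2b_1b_2b_3\lambda_1\lambda_2\lambda_3$, and this gives \eqref{eq:Gtau}.

For the last identity we write $\sigma_j=\sum_iy_i\theta_i^j$, where $y_1=\kappa b_1a_2a_3(\theta_3-\theta_2)$ and $y_2,y_3$ are obtained by permuting the indices cyclically. Then $\sigma_0\sigma_2-\sigma_1^2$ is the sum of the three cyclic permutations of
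\[
y_1y_2(\theta_1-\theta_2)^2=-D(\va)\cdot\kappa a_3b_1b_2(\theta_2-\theta_1).
\]
This sum equals $-D(\va)[\vb,M\vb,\va]=\tau_0D(\va)$.
\end{proof}

It follows from \eqref{eq:R} that $R(\va,\vb)=-R(\vb,\va)$. If $D(\vb)\neq 0$, then $\vb$ is not an eigenvector, and so $R(\,\cdot\,,\vb)$ is a non-zero cubic form. The next result exchanges a congruence modulo $D(\va)$, which varies along the line, for a congruence to the fixed modulus $R$.

\begin{lemma}\label{lem:switch}
Suppose that $d,\nu,M,\va$ satisfy (i) and (ii) of Lemma~\ref{lem:param} and that $z\equiv m\nu\bmod d$. Then for any $\vb\in\ZZ^3$ there is an integer $n$ such that
\begin{equation}\label{eq:switch}
nd=Rz-m(\sigma_1\tau_1-\sigma_2\tau_0)\quad\text{and}\quad n\sigma_0\equiv m\tau_0^2\bmod R.
\end{equation}
\end{lemma}
\begin{proof}
By (ii) we have $\sigma_{j+1}\equiv\nu\sigma_j\bmod d$. Thus $w_j=(z\sigma_j-m\sigma_{j+1})/d$ is an integer for $j=0,1$, and $n=\tau_1w_0-\tau_0w_1$ satisfies the first relation. From \eqref{eq:hankel} we obtain $\sigma_1w_0-\sigma_0w_1=m\tau_0$. Therefore
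\[
n\sigma_0=\sigma_0\tau_1w_0-\tau_0(\sigma_1w_0-m\tau_0)=Rw_0+m\tau_0^2.\qedhere
\]
\end{proof}

\section{Square values along congruences}\label{sec:sieve}
Our goal in this section is a uniform bound for the sets that arise on a single line.

\begin{definition}
Let $q$ be square-free and coprime to $210$, and let $1\leq q,N,L\leq B^{O(1)}$. We say that a set of pairs $(t,n)\in\ZZ^2$ is \emph{of type $(q,N,L)$} if there are non-zero polynomials $u,v\in\ZZ[t]$ and $\Phi\in\ZZ[t,n]$ such that
\begin{enumerate}[(i)]
\item $\deg u<\deg v\leq 2$, and the leading coefficients of $u$ and $v$ are coprime to $q$,
\item $\Phi$ has degree $3$ in $n$, and its leading coefficient $\phi(t)$ has degree at most $12$ and coefficients of size $B^{O(1)}$,
\item for every $(t,n)$ in the set, $\Phi(t,n)$ is a square and
\[
t\ll N,\quad n\ll L,\quad \gcd(v(t),q)=1,\quad nv(t)\equiv u(t)\bmod q.
\]
\end{enumerate}
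\end{definition}

For $q\ll L$ such a set trivially has $O(NL/q)$ elements. We improve on this with the square sieve of Heath-Brown \cite{HB84}.

\begin{prop}\label{prop:sieve}
Suppose that $q=q_0q_1q_2\ll L$, and that $P\geq B^\delta$ satisfies
\begin{equation}\label{eq:ranges}
P^{18}\ll q_0\ll N^2P^{-22}\quad\text{and}\quad q_1,q_2\ll NP^{-10}.
\end{equation}
Then any set of type $(q,N,L)$ has $O(B^\eps NL/(qP))$ elements.
\end{prop}
\begin{proof}
After multiplying $N$ and $L$ by constants, we may assume that $|t|\leq N$, $|n|\leq L$ and $q\leq L$. Let $\cP$ be the set of primes $P<p\leq 2P$ not dividing $q$, so that $\#\cP\gg P/\log P$. Put $\chi_p(x)=1$ if $x$ is congruent to a square modulo $p$, and $\chi_p(x)=-1$ otherwise. The cardinality in question is at most $(\#\cP)^{-2}\sum_{p,p'\in\cP}\Sigma(p,p')$, where
\[
\Sigma(p,p')=\sum_{\substack{|t|\leq N\\ \gcd(v(t),q)=1}}\ \sum_{n\equiv u(t)\overline{v(t)}\bmod q}F(n/L)\chi_p(\Phi(t,n))\chi_{p'}(\Phi(t,n)).
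\]
As $\Sigma(p,p)\ll NL/q$, the diagonal terms are satisfactory.

Suppose that $p\neq p'$ and put $\ell=pp'$. We expand
\[
\chi_p(\Phi(t,n))\chi_{p'}(\Phi(t,n))=\sum_{0\leq j<\ell}c_j(t)e(jn/\ell).
\]
The coefficients depend only on $t\bmod\ell$, and Parseval's identity shows that $\sum_j|c_j(t)|\leq\ell^{1/2}\leq 2P$. Poisson summation in $n$ now gives
\[
\Sigma(p,p')=\frac{L}{q}\sum_{0\leq j<\ell}\ \sum_{i\in\ZZ}\widehat F\Big(L\Big(\frac iq-\frac j\ell\Big)\Big)\sum_{\substack{|t|\leq N\\ \gcd(v(t),q)=1}}c_j(t)e\bigg(\frac{iu(t)\overline{v(t)}}{q}\bigg).
\]
Only the terms with $|i\ell-jq|<\ell$ contribute, and there are at most two of these for each $j$.

If $j=0$, then $i=0$. By the Chinese remainder theorem, $c_0(t)$ is the product of the averages of $\chi_p(\Phi(t,n))$ and $\chi_{p'}(\Phi(t,n))$ over $n$. When $p\nmid\phi(t)$, the polynomial $\Phi(t,\cdot)$ has degree $3$ modulo $p$. Since $\chi_p$ agrees with the Legendre symbol away from $0$, Weil's bound shows that the first average is then $O(p^{-1/2})$. Hence $c_0(t)\ll P^{-1}$ unless $p$ or $p'$ divides $\phi(t)$. A non-zero value $\phi(t)$ has $O(1)$ prime factors in $\cP$, and $\phi$ has at most $12$ zeros. On average over $p\neq p'$ we therefore have $\sum_t|c_0(t)|\ll 1+B^\eps N/P$, which is satisfactory.

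If $0<j<\ell$, then $i\ell-jq\neq 0$ because $\gcd(\ell,q)=1$. As $\gcd(i,q)$ divides this integer, we have $\gcd(i,q)<\ell$. We split $t$ into residue classes $t=t_0+\ell t'$, on which $c_j(t)$ is constant. Condition (i) is preserved by this substitution, and it implies the hypothesis of Lemma~\ref{lem:HB}. Applying that lemma with $Y\asymp N/P^2$ and $\Delta\ll P^2$, and using \eqref{eq:ranges}, we see that each sum over $t'$ is $O(B^\eps N\ell^{-1}P^{-2})$. Summing against $|c_j(t_0)|$ over all $j$ and $t_0$, we obtain a contribution $O(B^\eps NL/(qP))$ to $\Sigma(p,p')$. This completes the proof.
\end{proof}

When $N$ is somewhat larger than $q^{1/2}$ no factorisation is needed. We record this in the form in which it will be used for reducible polynomials.

\begin{corollary}\label{cor:family}
Let $B^{(1+110\delta)/3}\leq N\leq B^{9/10}$ and $L=B/N$, and fix $k_0$. Suppose that to each positive integer $r\ll L$ we attach $O(B^\eps)$ sets of type $(r^\flat,N,L)$, each with $O(B^{3\delta+\eps}N)$ elements. Then the sum of their cardinalities is $O(B^{1-\delta+\eps})$.
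\end{corollary}
\begin{proof}
By \eqref{eq:full}, there are $O(B^\eps(L/q)^{1/2})$ integers $r\ll L$ with $r^\flat=q$. Thus the values $q\leq LB^{-8\delta}$ account for $O(LB^{-4\delta+\eps})$ sets, which contribute $O(B^{1-\delta+\eps})$. For the remaining values we apply Proposition~\ref{prop:sieve} with $q_1=q_2=1$ and $P=B^{5\delta}$. The conditions \eqref{eq:ranges} hold since $q\geq B^{1/10-8\delta}$ and $N^3\geq BP^{22}$. The resulting contribution is
\[
\ll B^\eps\sum_{q>LB^{-8\delta}}\Big(\frac Lq\Big)^{1/2}\frac{NL}{qP}\ll\frac{B^{1+4\delta+\eps}}{P}=B^{1-\delta+\eps}.\qedhere
\]
\end{proof}

\section{Lines with a factorable modulus}\label{sec:lines}
We keep the notation of Section~\ref{sec:roots}. Let $B^{1/3}\leq A\leq B$ and put
\[
T=A^{1/1800}\quad\text{and}\quad U=A^{1/2}T^{212}=T^{1112}.
\]
Our set of directions is
\[
\cB=\{\vb\in\ZZ^3\colon\vb\text{ primitive},\ T/2<|\vb|\leq T,\ D(\vb)\neq 0\},
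\]
so that $\#\cB\asymp T^3$. We call a pair $(\va,\vb)$ \emph{good} if $R(\va,\vb)$ is divisible by a prime in $(U,2U]$ and by a prime in $(2U,4U]$. The aim of this section is to prove the following two results.

\begin{prop}\label{prop:good}
For all but $O(B^\eps A^3/T)$ vectors $\va\in\ZZ^3$ with $|\va|\leq A$, there are $\gg B^{-\eps}T^3$ vectors $\vb\in\cB$ such that $(\va,\vb)$ is good.
\end{prop}

\begin{prop}\label{prop:degenerate}
Fix $\vb\in\cB$ and $k_0$. For all but $O(B^\eps A^3/T)$ vectors $\va\in\ZZ^3$ with $|\va|\leq A$, the integer $R=R(\va,\vb)$ satisfies
\begin{equation}\label{eq:nondeg}
|R|\geq A^3T^{-3}\quad\text{and}\quad R^\sharp\leq T^{12}.
\end{equation}
\end{prop}

\subsection{Prime factors of prescribed size}
We use a second moment argument in the manner of Tur\'an, with an additional average over the directions. Let $\cP_1$ and $\cP_2$ be the sets of primes in $(U,2U]$ and $(2U,4U]$, respectively, that split completely in $E$. Above each such prime $p$ we fix a prime ideal $\mathfrak{p}$ of $\OO_E$, whose residue field is $\mathbb{F}_p$. Let $\cQ=\{p_1p_2\colon p_i\in\cP_i\}$. The prime ideal theorem gives
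\[
\mu=\sum_{s\in\cQ}\frac1s\asymp(\log B)^{-2}.
\]
For $s=p_1p_2\in\cQ$ we choose $\bm{w}_s\in\ZZ^3$ with $\bm{w}_s\equiv\vv_i\bmod\mathfrak{p}_i$ for $i=1,2$. For $\vb\in\cB$ we then define
\[
\omega_{\vb}(\va)=\#\{s\in\cQ\colon s\mid[\va,\vb,\bm{w}_s]\}=\prod_{i=1,2}\#\{p\in\cP_i\colon\mathfrak{p}\mid\lambda_i(\va,\vb)\}.
\]
By \eqref{eq:R}, any common prime factor of $s$ and $[\va,\vb,\bm{w}_s]$ divides $R(\va,\vb)$. In particular $(\va,\vb)$ is good whenever $\omega_{\vb}(\va)>0$.

If $\va\notin\ZZ\vb$, then $\lambda_1$ and $\lambda_2$ cannot both vanish. Otherwise $\vb$ would lie in the span of $\vv_1$ and $\vv_2$, and \eqref{eq:D} would give $D(\vb)=0$. Consequently
\begin{equation}\label{eq:omega}
\omega_{\vb}(\va)\ll\begin{cases}\log^2(2+|\va|)&\text{if }\lambda_1\lambda_2\neq 0,\\ U\log(2+|\va|)&\text{if }\va\notin\ZZ\vb,\\ U^2&\text{in all cases.}\end{cases}
\end{equation}
We also have the Fourier expansion
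\begin{equation}\label{eq:fourier}
\omega_{\vb}(\va)=\sum_{s\in\cQ}\frac1s\sum_{0\leq h<s}e(\va\cdot\bm{\xi}_{\vb}(s,h)),\quad\text{where }\bm{\xi}_{\vb}(s,h)=\frac hs\,\vb\wedge\bm{w}_s.
\end{equation}

Let us say that $\vb,\vb'\in\cB$ are \emph{transverse} if $R(\vb,\vb')\neq 0$. Each $\vb$ is transverse to all but $O(T^2)$ elements of $\cB$. Since $R(\vb,\vb')\ll T^6$ is smaller than $U$, for a transverse pair we have
\begin{equation}\label{eq:coprime}
\gcd([\vb,\vb',\bm{w}_s],s)=1\quad\text{for all }s\in\cQ.
\end{equation}
The moduli $s$ are larger than $A$, and so we need to know that the frequencies in \eqref{eq:fourier} do not cluster.

\begin{lemma}\label{lem:spacing}
Let $\vb,\vb'\in\cB$ be transverse and let $\bm{\xi}\in\RR^3$ satisfy $\bm{\xi}\cdot\vb'=0$. Then
\[
\#\{(s,h)\colon s\in\cQ,\ 0<h<s,\ \|\bm{\xi}_{\vb}(s,h)-\bm{\xi}\|\leq 1/A\}\ll B^\eps U^4TA^{-3/2}.
\]
\end{lemma}
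\begin{proof}
Choose a standard basis vector $\bm{e}$ with $[\vb,\vb',\bm{e}]\neq 0$. By Dirichlet's theorem there is an integer $1\leq j\leq A^{1/2}$ with $\|j\bm{\xi}\cdot\bm{e}\|\leq A^{-1/2}$. Given a pair $(s,h)$ as in the statement, let $h_1$ and $h_2$ be residues of least absolute value such that
\[
h_1\equiv h[\vb',\vb,\bm{w}_s]\bmod s\quad\text{and}\quad h_2\equiv jh[\bm{e},\vb,\bm{w}_s]\bmod s.
\]
Taking the scalar product of $\bm{\xi}_{\vb}(s,h)-\bm{\xi}$ with $\vb'$ and with $j\bm{e}$ shows that
\[
h_1\ll U^2T/A=T^{425}\quad\text{and}\quad h_2\ll U^2A^{-1/2}.
\]
By \eqref{eq:coprime} we have $h_1\neq 0$, and $h$ is determined by $s$ and $h_1$. As $|h_1|<U$, we see that $h_1$, and hence also $h$, is coprime to $s$.

Now put $\bm{u}=h_2\vb'-jh_1\bm{e}$, which does not lie in $\ZZ\vb$. We have $h[\bm{u},\vb,\bm{w}_s]\equiv h_2h_1-h_1h_2=0\bmod s$, and therefore $s\mid[\bm{u},\vb,\bm{w}_s]$. Thus each pair $(h_1,h_2)$ arises from at most $\omega_{\vb}(\bm{u})$ pairs $(s,h)$. By \eqref{eq:omega} this is $O(B^\eps)$, unless $\lambda_i(\bm{u},\vb)=0$ for $i=1$ or $i=2$, in which case it is $O(B^\eps U)$. The latter happens for at most two values of $h_2$ for each $h_1$, because $\lambda_i(\vb',\vb)\neq 0$ by \eqref{eq:R}. The total is therefore
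\[
\ll B^\eps\frac{U^2T}{A}\big(U^2A^{-1/2}+U\big),
\]
which suffices since $U\geq A^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Let $\EE$ denote the mean with respect to the probability measure on $\ZZ^3$ that gives $(x_1,x_2,x_3)$ a mass proportional to $\prod_iF(x_i/A)$. Every $\va$ with $|\va|\leq A$ has mass $\gg A^{-3}$. By Poisson summation, $\EE\,e(\va\cdot\bm{\xi})=0$ unless $\|\bm{\xi}\|\leq 1/A$. Hence \eqref{eq:fourier} and Lemma~\ref{lem:spacing} with $\bm{\xi}=\bm{0}$ give
\begin{equation}\label{eq:first}
\EE\,\omega_{\vb}=\mu+O(B^\eps U^2TA^{-3/2})=\mu+O(T^{-1}).
\end{equation}

Next let $\vb$ and $\vb'$ be transverse, and expand $\EE(\omega_{\vb}\omega_{\vb'})$ by \eqref{eq:fourier}. The terms with $h=h'=0$ give $\mu^2$. Every other term is $O(U^{-4})$, and it vanishes unless
\begin{equation}\label{eq:close}
\|\bm{\xi}_{\vb}(s,h)+\bm{\xi}_{\vb'}(s',h')\|\leq 1/A.
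\end{equation}
By symmetry it is enough to count the solutions with $h\neq 0$. Taking the scalar product with $\vb$ gives $\|h'[\vb,\vb',\bm{w}_{s'}]/s'\|\leq 3T/A$. By \eqref{eq:coprime} this leaves $O(U^2T/A)$ values of $h'$ for each $s'$, and so $O(U^4T/A)$ pairs $(s',h')$. For each of them we apply Lemma~\ref{lem:spacing} with $\bm{\xi}=-\bm{\xi}_{\vb'}(s',h')$. It follows that \eqref{eq:close} has $O(B^\eps U^8T^2A^{-5/2})$ such solutions. Since $U^4T^2A^{-5/2}=T^{-50}$, we conclude that
\begin{equation}\label{eq:second}
\EE(\omega_{\vb}\omega_{\vb'})=\mu^2+O(T^{-1}).
\end{equation}

To deal with the remaining pairs we truncate. Let $\omega^*_{\vb}(\va)=\omega_{\vb}(\va)$ if $\lambda_1\lambda_2\neq 0$, and let $\omega^*_{\vb}(\va)=0$ otherwise. The vectors with $\lambda_1\lambda_2=0$ lie in a union of two planes, so \eqref{eq:omega} gives
\[
\EE(\omega_{\vb}-\omega^*_{\vb})\ll B^\eps U/A+U^2/A^2\ll T^{-1}.
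\]
Thus \eqref{eq:first} also holds for $\omega^*_{\vb}$. For transverse pairs, $\EE(\omega^*_{\vb}\omega^*_{\vb'})$ is bounded above by \eqref{eq:second}. The other pairs form a proportion $O(T^{-1})$ of $\cB^2$, and for them $\EE(\omega^*_{\vb}\omega^*_{\vb'})\ll B^\eps$ by \eqref{eq:omega}. Therefore the average $\Omega=(\#\cB)^{-1}\sum_{\vb\in\cB}\omega^*_{\vb}$ satisfies
\[
\EE(\Omega-\mu)^2=\EE\,\Omega^2-2\mu\,\EE\,\Omega+\mu^2\ll B^\eps T^{-1}.
\]
Hence $\Omega(\va)\geq\mu/2$ for all but $O(B^\eps A^3/T)$ vectors with $|\va|\leq A$. As $\omega^*_{\vb}(\va)\ll B^\eps$ in this range, the proposition follows.
\end{proof}

\subsection{Degenerate moduli}
The square-full part of $R$ is handled by a lattice argument of the kind used by Greaves \cite{Greaves} for binary forms.

\begin{proof}[Proof of Proposition~\ref{prop:degenerate}]
Choose $\bm{e}\in\ZZ^3$ with $|\bm{e}|\leq 2$ and $R(\bm{e},\vb)\neq 0$. The vectors with $|\va|\leq A$ lie in $O(A^2)$ cosets $\va_0+\ZZ\bm{e}$, and $R(\va_0+t\bm{e},\vb)$ has degree $3$ in $t$. By \eqref{eq:small}, the first inequality in \eqref{eq:nondeg} fails for $O(A^3/T)$ vectors.

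Suppose now that $R\neq 0$ and that $f=R^\sharp>T^{12}$. Note that $f\ll(AT)^3$. By \eqref{eq:R} there is a factorisation $f\OO_E=\mathfrak{f}_0\mathfrak{f}_1\mathfrak{f}_2\mathfrak{f}_3$ with $\mathfrak{f}_0\mid V$, such that $\va$ belongs to the lattice
\[
\Gamma=\{\bm{x}\in\ZZ^3\colon\mathfrak{f}_i\mid\lambda_i(\bm{x},\vb)\text{ for }i=1,2,3\}.
\]
There are $O(B^\eps)$ such lattices for each $f$. As $\vb\in\Gamma$ is primitive, $\Gamma$ has a basis $\bm{x},\bm{y},\vb$, and its index in $\ZZ^3$ is $I=|[\bm{x},\bm{y},\vb]|$. For $i<j$ the ideal $\mathfrak{f}_i\mathfrak{f}_j$ divides
\[
\lambda_i(\bm{x},\vb)\lambda_j(\bm{y},\vb)-\lambda_j(\bm{x},\vb)\lambda_i(\bm{y},\vb)=\pm I\,[\vv_i,\vv_j,\vb].
\]
The product of the three determinants $[\vv_i,\vv_j,\vb]$ is $\pm\kappa^2D(\vb)/V$ by \eqref{eq:D}. Hence $f^2$ divides $V\kappa^2D(\vb)I^3$ in $\OO_E$, and taking norms yields $I\gg f^{2/3}/T$.

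If the vectors of $\Gamma$ with $|\va|\leq A$ span $\RR^3$, then there are $O(A^3/I)$ of them. By \eqref{eq:full}, these lattices contribute
\[
\ll B^\eps A^3T\sum_{f>T^{12}}f^{-2/3}\ll B^\eps A^3/T,
\]
where $f$ runs over the possible values of $R^\sharp$.

For every other lattice, the vectors in question lie in a rational plane containing $\vb$. By \eqref{eq:full}, the number of planes obtained in this way is $J\ll B^\eps(AT)^{3/2}$. If such a plane has primitive normal vector $\bm{n}$, then $\va\wedge\vb$ is a non-zero integer multiple of $\bm{n}$ of size $O(AT)$. Each value of $\va\wedge\vb$ is taken by $O(A)$ vectors $\va$, so the plane contributes $O(A^2T/|\bm{n}|)$. All the normal vectors are orthogonal to $\vb$, and hence the $j$th shortest one has length $\gg j^{1/2}$. The planes therefore contribute $O(A^2TJ^{1/2})=O(B^\eps A^{11/4}T^{7/4})$, which is satisfactory.
\end{proof}

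\section{Divisors of cubic polynomials}\label{sec:divisors}
In this section we prove Proposition~\ref{prop:main}. For $(d,z)\in\cS$ we choose $\nu$ with $z\equiv m\nu\bmod d$, so that $g(\nu)\equiv 0\bmod d$. It follows from \eqref{eq:roots} that
\begin{equation}\label{eq:fibre}
\#\{z\colon(d,z)\in\cS\}\ll B^{3\delta+\eps}\quad\text{for every }d.
\end{equation}
Put $A_0=B^{(1+110\delta)/3}$. We distinguish three cases, according to the way in which $d$ is distributed among the irreducible factors $g_i$ of $g$. If $g$ is irreducible, only the first one occurs.

\medskip
\textbf{Case 1:} $\gcd(d,g_i(\nu))\leq A_0^{\deg g_i}$ for all $i$. Lemma~\ref{lem:param} attaches to $(d,z)$ a matrix $M\in\mathcal{M}$ and a vector $\va$ with $D(\va)=d$ and $|\va|\leq A$, where $A\geq A_0$ is a constant multiple of $A_0$. We may fix $M$. By \eqref{eq:fibre}, each $\va$ is attached to $O(B^{3\delta+\eps})$ pairs. We claim that the number of pairs in this case is
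\begin{equation}\label{eq:claim}
\ll B^{3\delta+\eps}A^3/T.
\end{equation}
This is $O(B^{1+113\delta-1/5400+\eps})$, which is sufficient because $114\delta<1/5400$.

The exceptional vectors in Proposition~\ref{prop:good} make an acceptable contribution to \eqref{eq:claim}. Every other $\va$ forms a good pair with a proportion $\gg B^{-\eps}$ of the elements of $\cB$. It is therefore enough to prove the bound \eqref{eq:claim}, for each fixed $\vb\in\cB$, for the number of $(d,z)$ such that $(\va,\vb)$ is good. We take $k_0=210mD(\vb)$. By Proposition~\ref{prop:degenerate} we may also assume that \eqref{eq:nondeg} holds.

The remaining vectors lie on $O(A^2T)$ lines $\va=\va_0+t\vb$, where $|\va_0|\leq A$ and $t\ll A/T$. Fix one of these lines. On it $R$ and $\tau_0$ are constant, and we put $q=R^\flat\geq A^3T^{-15}$. We first note that $\gcd(\tau_0,q)=1$. Indeed, if a prime $p\mid q$ divided $\tau_0$, then \eqref{eq:Gtau} would give $p\mid\tau_1$ and then $p^3\mid RD(\vb)$, contrary to the definition of $R^\flat$.

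Let $D(t)$, $v(t)$ and $S(t)$ be the polynomials in $\ZZ[t]$ obtained by restricting $D(\va)$, $\sigma_0$ and $\sigma_1\tau_1-\sigma_2\tau_0$ to the line. Thus $v$ is linear with leading coefficient $\tau_0$. For each $(d,z)$, Lemma~\ref{lem:switch} supplies an integer $n$ such that
\[
d=D(t),\quad z=\frac{nD(t)+mS(t)}{R},\quad nv(t)\equiv m\tau_0^2\bmod q.
\]
In particular $(t,n)$ determines $(d,z)$. As $m\tau_0^2$ is coprime to $q$, so is $v(t)$. Both $R$ and $S(t)$ are $O(A^3T^3)$, while $|z|$ and $m$ are at most $B^{3\delta}d$. Hence $n\ll B^{3\delta}A^3T^3$. Finally, the polynomial
\[
\Phi(t,n)=R^4\,\Psi\Big(D(t),\frac{nD(t)+mS(t)}{R}\Big)
\]
has integer coefficients and takes a square value at $(t,n)$. It has degree $3$ in $n$, with leading coefficient $\psi RD(t)^4$. We have shown that the pairs $(t,n)$ form a set of type $(q,N,L)$, where
\[
N=A/T\quad\text{and}\quad L=B^{3\delta}A^3T^3.
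\]

Since $(\va,\vb)$ is good, $R$ has prime factors $q_1\in(U,2U]$ and $q_2\in(2U,4U]$. They divide $q$ because $R^\sharp\leq T^{12}<U$. Writing $q=q_0q_1q_2$ and recalling that $U^2=AT^{424}$, we find that
\[
A^2T^{-439}\ll q_0\ll A^2T^{-421}.
\]
If we take $P=T^{19}$, then $P^{18}=T^{342}$, $N^2P^{-22}=A^2T^{-420}$ and $NP^{-10}=T^{1609}$. Thus \eqref{eq:ranges} holds, and Proposition~\ref{prop:sieve} shows that the line contributes
\[
\ll B^\eps\frac{NL}{qP}\ll B^{3\delta+\eps}\frac{A}{T^2}.
\]
Summing over the $O(A^2T)$ lines establishes \eqref{eq:claim}.

\medskip
In the other two cases we have $g=(Z-\theta)g_2$, where $\theta\in\ZZ$ and $g_2$ is a monic separable quadratic polynomial with $g_2(\theta)\neq 0$.

\medskip
\textbf{Case 2:} $t=\gcd(d,\nu-\theta)>A_0$. We may restrict to a dyadic range $N<t\leq 2N$ with $N\geq A_0$. Write
\[
d=rt\quad\text{and}\quad z=\theta m+nt,
\]
so that $r$ and $n$ are integers of size $O(B/N)$ and $r\mid g_2(\nu)$. For fixed $r$ and $n$ the pairs $(d,z)$ lie on a line. If $N>B^{9/10}$, the contribution is therefore $O(B^{1/5+2/3})$, which is satisfactory.

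If $N\leq B^{9/10}$, we take $k_0=210mg_2(\theta)$ and group the pairs according to $r$ and the class of $\nu$ modulo $r$. By \eqref{eq:roots} there are $O(B^\eps)$ classes for each $r$. If $\nu_0\neq\theta$ represents one of them, then
\[
nt\equiv m(\nu_0-\theta)\bmod r.
\]
Any common prime factor of $r$ and $\nu_0-\theta$ divides $g_2(\theta)$. Hence the right-hand side is coprime to $r^\flat$, and so is $t$. Moreover, $\Psi(rt,\theta m+nt)$ has degree $3$ in $n$, with leading coefficient $\psi rt^4$. Each group therefore gives a set of type $(r^\flat,N,B/N)$, which has $O(B^{3\delta+\eps}N)$ elements by \eqref{eq:fibre}. By Corollary~\ref{cor:family} the contribution is $O(B^{1-\delta+\eps})$.

\medskip
\textbf{Case 3:} $g_2$ is irreducible and $d_2=\gcd(d,g_2(\nu))>A_0^2$. We restrict to a range $N^2<d_2\leq 4N^2$ with $A_0\leq N\leq B^{1/2}$. The integer $d_1=d/d_2$ is at most $B/N^2$ and divides $\nu-\theta$. Applying Lemma~\ref{lem:param} to $g_2$, $d_2$ and $\nu$, we obtain a $2\times 2$ matrix $M$, which we may fix, and a primitive vector $\va=(t,b)$ with $|\va|\ll N$. Let $(\alpha,\gamma)$ be the first column of $M$. Then $\gamma\neq 0$ because $g_2$ is irreducible, and
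\[
d_2=\det(\va,M\va)=Q(t,b)
\]
for an integral quadratic form $Q$ with $Q(1,0)=\gamma$. As $\va$ is primitive and $d_2$ is large, we have $b\neq 0$.

Part (ii) of the lemma with $\bm{x}=(1,0)$ gives $d_2\mid\gamma t+(\nu-\alpha)b$. Therefore
\[
n=\frac{bz+m(\gamma t-\alpha b)}{d_2}
\]
is an integer of size $O(B/N)$. Since $z\equiv\theta m\bmod d_1$, it satisfies
\[
nQ(t,b)\equiv m(\gamma t+(\theta-\alpha)b)\bmod r,\quad\text{where }r=|b|d_1\ll B/N.
\]
We take $k_0=210m\gamma g_2(\theta)$ and group the pairs according to $b$ and $d_1$. This produces $O(B^\eps)$ groups for each $r$, and within a group $(t,n)$ determines $(d,z)$. A common prime factor of $d_2$ and $b$ divides $\gamma$, and a common prime factor of $d_2$ and $d_1$ divides $g_2(\theta)$. Hence $Q(t,b)$ is coprime to $r^\flat$. The polynomial
\[
b^4\,\Psi\Big(d_1Q(t,b),\frac{nQ(t,b)-m(\gamma t-\alpha b)}{b}\Big)\in\ZZ[t,n]
\]
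has degree $3$ in $n$, with leading coefficient $\psi bd_1Q(t,b)^4$. So each group again gives a set of type $(r^\flat,N,B/N)$, with $O(B^{3\delta+\eps}N)$ elements by \eqref{eq:fibre}. Corollary~\ref{cor:family} bounds the contribution by $O(B^{1-\delta+\eps})$. This completes the proof of Proposition~\ref{prop:main}.

\section{Integral points on cubic surfaces}\label{sec:surfaces}
\subsection{Surfaces with an Eckardt point}
We now prove Theorem~\ref{th:surface}. Let $c\neq 0$ be the coefficient of $Z^3$ in $C$. Multiplying \eqref{eq:surface} by $c^2$ and taking $cy$ and $cz$ as new variables, we may assume that $c=1$, at the cost of multiplying $B$ by a constant. Then $G(Z,W)=C(0,Z,W)$ is as in Proposition~\ref{prop:main}. As $X$ does not divide $C(X,Z,m)$, the surface is geometrically irreducible. By Lemma~\ref{lem:plane} we may discard the points with $xG(z,m)=0$. For the others, \eqref{eq:surface} shows that
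\[
x\mid G(z,m)\quad\text{and}\quad G(z,m)\ll|x|B^2,
\]
and each pair $(x,z)$ comes from at most two points.

Put $h=\gcd(z,m)$ and write $z=hz'$, $m=hm'$ and $x=d_0d$, where $d\geq 1$ and $d_0=\pm\gcd(x,h^3)$. Both $h$ and $d_0$ divide $m^3$, so we may fix them at the cost of a factor $O(B^\eps)$. We then have
\[
d\mid G(z',m')\quad\text{and}\quad 0<|G(z',m')|\ll dB^2.
\]
Since $G$ is monic in $Z$ and $\gcd(z',m')=1$, we also have $\gcd(d,m')=1$.

If $d<B^{1-3\delta}$, then \eqref{eq:small} leaves $O(B^{1-\delta})$ values of $z'$, and each of them allows $O(B^\eps)$ values of $d$. Let $\cS$ be the set of the remaining pairs $(d,z')$. A line meeting $\cS$ in at least two points corresponds to a plane over $\QQ$ in $(x,y,z)$-space. By Lemma~\ref{lem:plane} it contains at most $B^{2/3}$ elements of $\cS$. Moreover, the polynomial
\[
\Psi(X,Z)=d_0X\,C(d_0X,hZ,m)
\]
has leading coefficient $d_0h^3X$ in $Z$, and $\Psi(d,z')=(xy)^2$. Proposition~\ref{prop:main}, with $m'$ in place of $m$, now gives $\#\cS\ll B^{1-\delta+\eps}$. As $\delta>\eta$, we obtain the bound in Theorem~\ref{th:surface}. All the estimates we have used are effective, and the prime ideal theorem was applied only to the fixed field $E$. Hence the implied constant is effectively computable.

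\subsection{Sums of three cubes}
Let $k\neq 0$ and $1\leq m\leq B$. The invertible substitution $(X,Y,Z)=(x+y,3(x-y),z)$ transforms the surface $x^3+y^3+z^3=km^3$ into
\[
XY^2=12(km^3-Z^3)-3X^3,
\]
to which Theorem~\ref{th:surface} applies. Up to a permutation of the variables, the $27$ lines on the original surface are given by $x+\zeta y=z-\vartheta m=0$, where $\zeta^3=1$ and $\vartheta^3=k$. Any integral point on such a line satisfies $x+y=0$. Hence there are $O_k(B^{1-\eta})$ solutions in $\ZZ^3\cap[-B,B]^3$ with $(x+y)(y+z)(z+x)\neq 0$.

Taking $m=1$ gives the first assertion of Theorem~\ref{th:cubes}. If $k$ is a cube, the trivial solutions lie on three lines, each with $2B+O_k(1)$ integral points in the box, and the second assertion follows. Finally, a solution in positive integers is non-trivial and has size at most $k^{1/3}m$. Taking $B=k^{1/3}m$ therefore proves Corollary~\ref{cor:r3}.

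\end{document}
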